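# Return times theorems for group actions and for polynomial iterates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Zorin-Kranich's multiple term Wiener–Wintner return times theorem, with its characteristic factors, from $\mathbb Z$ to all locally compact second countable amenable groups. It holds along every Følner sequence for which the pointwise ergodic theorem holds. We also prove it for random walk averages on arbitrary finitely generated groups and for Cesàro spherical averages on free groups. By a different method we prove a polynomial return times theorem: for almost every $x$, the sequence $f(T^nx)$ is a universally good weight for pointwise ergodic averages along polynomials.

## 1. Introduction

Let $G$ be a locally compact second countable (lcsc) group. A *system* is a standard Borel probability space with a Borel measure-preserving $G$-action. All functions are Borel.

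A statement holds for *universally almost every* (u.a.e.) $x_0,\dots,x_k$ if the following is true. For every ergodic system $(X_0,\mu_0)$ and bounded function $f_0$ on it there is a full measure set of $x_0$ such that, for every ergodic $(X_1,\mu_1)$ and bounded $f_1$, there is a full measure set of $x_1$ such that, and so on up to $x_k$, the statement holds. Thus each system may depend on all earlier points.

### Known results

For $G=\mathbb Z$, the averages $\frac1N\sum_{n\le N}\prod_{i=0}^k f_i(T_i^nx_i)$ converge u.a.e. This is Bourgain's return times theorem [B] for $k=1$, and Rudolph's theorem [R2] in general. Assani and Presser [AP] found a characteristic factor for $f_0$. Zorin-Kranich [Z1] added nilsequence weights, characteristic factors for all terms, and arbitrary tempered Følner sequences in $\mathbb Z$.

For other amenable groups, the case $k=1$ was proved by Ornstein and Weiss [OW] under the Tempelman condition. Zorin-Kranich [Z2] proved it for tempered strong Følner sequences in lcsc groups. Other extensions of the case $k=1$ concern unbounded functions [DLTT] and iterates $\lfloor\alpha n\rfloor$ [Kr]. See [BK] for a recent account of the known good weights.

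I know of no earlier multiple term theorem for general amenable groups, and of no return times theorem for nonamenable groups or with nonlinear polynomial iterates in the last system.

### New results

Let $(\beta_N)$ be probability measures on $G$, and put $A_Nf(x)=\int f(gx)\,d\beta_N(g)$. We consider two types of sequences.

**Type I.** We have $\|g\beta_N-\beta_N\|_{TV}\to0$ for each $g\in G$, and $A_Nf$ converges a.e. for every bounded $f$ on every ergodic system.

Normalized Haar measures on a tempered Følner sequence are of this type, and every amenable lcsc group has such a sequence [Li].

**Type II.** The group $G$ is countable and $\beta_N=\frac1N\sum_{n=1}^N\operatorname{law}(b_n\cdots b_1)$. Here $b=(b_n)_{n\in\mathbb Z}$ is a stationary process with law $\mathbf p$ and values in a finite set $\Sigma\subset G$. We require that
$$\hat T(x,b)=(b_1x,(b_{n+1})_n)$$
be ergodic for $\mu\otimes\mathbf p$ whenever $(X,\mu)$ is an ergodic system.

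One example is $\frac1N\sum_{n\le N}p^{*n}$, where $p$ is a probability measure whose finite support generates $G$ [Ka]. Another is the Cesàro mean of the uniform measures on spheres in a free group of finite rank at least two, obtained from the nonbacktracking walk [Bu].

An *$l$-step nilsystem* is a space $L/\Gamma$, where $L$ is a nilpotent Lie group of step at most $l$ and $\Gamma$ is a discrete cocompact subgroup, with $G$ acting through a continuous homomorphism $\tau:G\to L$. For $l=0$ it is a point. An *$l$-step nilsequence* is a uniform limit of functions $g\mapsto F(\tau(g)u)$ with $u\in L/\Gamma$ and $F$ continuous. The Host–Kra seminorms $U^s$ are recalled in Section 3.

**Theorem A.** *Let $(\beta_N)$ be of type I or II, and let $k,l\ge0$. For u.a.e. $x_0,\dots,x_k$ and every $l$-step nilsequence $a$, the averages*
$$\int a(g)\prod_{i=0}^k f_i(gx_i)\,d\beta_N(g)$$
*converge. The limit is zero if $\|f_0\|_{U^{k+l+1}}=0$, or if $\|f_i\|_{U^{k+l+2-i}}=0$ for some $1\le i\le k$.*

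The Wiener–Wintner return times theorem of [Z1] is the case of a tempered Følner sequence in $\mathbb Z$. For Følner sequences our hypothesis is necessary, since it is the case $k=l=0$ of the conclusion.

**Theorem B.** *Let $(X,\mu,T)$ be an ergodic $\mathbb Z$-system and let $f$ be bounded. There is a set $X'\subset X$ of full measure with the following property. Let $x\in X'$, let $S_1,\dots,S_m$ be commuting automorphisms of a standard probability space $(Y,\nu)$, let $P_1,\dots,P_m\in\mathbb Z[n]$, and let $h\in L^q(\nu)$ with $q>1$. Then*
$$\frac1N\sum_{n=1}^N f(T^nx)\,h\big(S_1^{P_1(n)}\cdots S_m^{P_m(n)}y\big)$$
*converges for $\nu$-a.e. $y$.*

Theorem B contains both the return times theorem for bounded $f$ and Bourgain's polynomial ergodic theorem. For example, the pointwise ergodic theorem holds along the squares of the return times of a typical point to a set of positive measure. Theorem B has one dynamical weight; I do not prove a multiple term polynomial theorem.

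### Methods

The proof of Theorem A (Sections 2–3) builds on the self-sampling criterion of Bourgain, Furstenberg, Katznelson and Ornstein [B, Appendix], and on Rudolph's joinings and fully generic points [R1, R2]. The new difficulty is that the law of $(y,gy)$ need not be invariant when $G$ is nonabelian. We overcome it by proving a return times theorem relative to a base system and enlarging the base at each inductive step. The Host–Kra structure theorem is not used.

The proof of Theorem B (Sections 4–6) follows Bourgain's Fourier-analytic strategy for the linear case; compare [DLTT, Kr]. Its main new ingredient is Proposition 8, which controls the large polynomial exponential sums of a typical orbit at all scales simultaneously.

## 2. Good points

In Sections 2–3, spaces are compact metrizable $G$-spaces, and maps between them are continuous and equivariant. Measures are probability measures, not necessarily invariant.

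For type I, call $w\in W$ *generic* if $\beta_N*\delta_w$ has a weak* limit $m_w$. For type II, call $w$ *generic* if there is a $G$-invariant measure $m_w$ such that, for $\mathbf p$-a.e. $b$, the forward $\hat T$-orbit of $(w,b)$ equidistributes for $m_w\otimes\mathbf p$.

In both cases $m_w$ is invariant, $\beta_N*\delta_w\to m_w$, and maps send generic points to generic points. If $\nu$ is invariant, then $\nu$-a.e. $y$ is generic, $\nu=\int m_y\,d\nu$ is the ergodic decomposition, and
$$A_NH(y)\to m_y(H)\quad\text{a.e., for every bounded }H. \tag{1}$$
These facts follow by treating each ergodic component, using the mean ergodic theorem for type I and Birkhoff's theorem for type II.

Write $\bar\sigma=\lim_N\beta_N*\sigma$ when this limit exists. If $\sigma$ is carried by generic points, then $\bar\sigma=\int m_w\,d\sigma$, and we define a measure on $W\times W^{\mathbb N}$ by
$$D\sigma=\int\delta_w\otimes m_w^{\otimes\mathbb N}\,d\sigma(w).$$

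**Definition.** A point $w$ is *$0$-good* if it is generic and $m_w$ is ergodic. It is *$(k+1)$-good* if it is $0$-good and $D\delta_w$-a.e. point is $k$-good. It is *good* if it is $k$-good for every $k$. A measure is $k$-good if it is carried by $k$-good points.

These are Borel conditions. They are preserved by maps and are unaffected by restriction to a closed invariant subset. A measure $\sigma$ is $(k+1)$-good exactly when it is $0$-good and $D\sigma$ is $k$-good. Since $D$ preserves invariance, every invariant measure is carried by good points.

Fix an invariant measure $P$ on a space $\Omega$. A measure *over $P$* is a measure $\sigma$ on a space $W$, together with a map $W\to\Omega$ sending $\sigma$ to $P$. Write $\sigma=\int\sigma^\omega\,dP$ for its disintegration. For two such measures put
$$\sigma\times_P\nu=\int\sigma^\omega\otimes\nu^\omega\,dP(\omega),$$
a measure on the fibre product $W\times_\Omega Y$. Write $\nu^\infty$ for the countable fibre power of $\nu$.

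We say that $(\sigma,\nu)$ *splits over $P$* if $\sigma\times_P\nu$-a.e. $(w,y)$ is generic and
$$m_{(w,y)}=m_w\times_{m_\omega}m_y,$$
where $\omega$ is the common image of $w$ and $y$.

**Lemma 1.** *Let $\sigma$ and $\nu$ be measures over $P$, with $\nu$ invariant.*

(a) *If $\bar\sigma$ exists, then $\overline{\sigma\times_P\nu}=\bar\sigma\times_P\nu$.*

(b) *If $(\sigma,\nu)$ splits over $P$, then $D(\sigma\times_P\nu)=D\sigma\times_{DP}D\nu$.*

(c) *If $\sigma$ is carried by generic points, then it is $0$-good if and only if $\overline{D\sigma}=D\bar\sigma$.*

*Proof.* (a) Let $F,H$ be continuous and $H_0=\mathbb E_\nu(H\mid\Omega)$. By invariance of $\nu$,
$$\int F(gw)H(gy)\,d(\sigma\times_P\nu)=\int F(gw)H_0(g\omega)\,d\sigma.$$
Approximate $H_0$ in $L^1(P)$ by continuous functions. The error is uniform in $g$ because $P$ is invariant. Now average over $\beta_N$.

(b) We can sample $D(\sigma\times_P\nu)$ as follows. Choose $\omega\sim P$, then independent $\omega_i\sim m_\omega$, then $(w,y)\sim\sigma^\omega\otimes\nu^\omega$. Finally choose independently $(w_i,y_i)\sim(m_w)^{\omega_i}\otimes(m_y)^{\omega_i}$. Given $(\omega,(\omega_i))$, the families $(w,(w_i))$ and $(y,(y_i))$ are independent.

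(c) We have $\overline{D\sigma}=\int m_w\otimes m_w^{\otimes\mathbb N}\,d\sigma$ and $D\bar\sigma=\int Dm_w\,d\sigma$. These agree if $m_w$ is a.e. ergodic. Conversely, if they agree, integrating $F(w_1)F(w_2)$ for real $F\in C(W)$ gives
$$\int m_w(F)^2\,d\sigma(w)=\iint m_{w'}(F)^2\,dm_w(w')\,d\sigma(w).$$
By the equality case of Jensen's inequality and separability, for a.e. $w$ we have $m_{w'}=m_w$ for $m_w$-a.e. $w'$. Thus $m_w$ is ergodic. ∎

**Lemma 2 (relative return times theorem).** *Assume type I. Let $\rho$ be a measure over $P$ carried by generic points, and put $\mu=\bar\rho$. Suppose that $\rho\times_P\mu$-a.e. point is generic. Then, for every invariant $\nu$ over $P$, $\rho\times_P\nu$-a.e. point is generic. If $(\rho,\mu)$ splits over $P$, so does $(\rho,\nu)$.*

*Proof.* Let $\rho$ live on $W$ and $\nu$ on $Y$, and put $\sigma=\rho\times_P\nu$. Functions in this proof are real. Let $V\subset L^2(\nu)$ be the linear span of the bounded functions
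$$H(y)=\int\phi(w',y)F'(w')\,d\lambda^y(w'). \tag{2}$$
Here $\lambda=\int\lambda^y\otimes\delta_y\,d\nu$ is any invariant measure on $W\times_\Omega Y$ with marginals $\mu,\nu$, the function $\phi\in L^\infty(\lambda)$ is invariant, and $F'\in C(W)$. Let $\Pi$ be the orthogonal projection onto $\overline V$. Fix $F\in C(W)$ with $|F|\le1$.

*Step 1: convergence on $V$.* Let $H$ be as in (2). For each $g$, invariance gives $H(gy)=\int\phi(w',y)F'(gw')\,d\lambda^y(w')$ a.e. If $(w,y)\sim\sigma$ and then $w'\sim\lambda^y$, the pair $(w,w')$ has law $\rho\times_P\mu$, so it is generic. By Fubini's theorem and dominated convergence, $\sigma$-a.e.,
$$A_N(F\otimes H)(w,y)\to\int\phi(w',y)\,m_{(w,w')}(F\otimes F')\,d\lambda^y(w'). \tag{3}$$

*Step 2: for every bounded $H$,*
$$\int\limsup_N|A_N(F\otimes H)|\,d\sigma\le\|\Pi H\|_2. \tag{4}$$
Choose measurable indices $N_j(u)\ge j$ and signs $\epsilon_j(u)$ such that $\epsilon_jA_{N_j}(F\otimes H)$ tends pointwise to the limsup. Put
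$$\lambda_j=\int\beta_{N_j(u)}*\delta_u\,d\sigma(u),\qquad \lambda_j'=\int\epsilon_j(u)\,\beta_{N_j(u)}*\delta_u\,d\sigma(u).$$
Along a subsequence these converge weak* to a measure $\lambda$ and a signed measure $\lambda'$. Both are invariant, because $\|g\beta_N-\beta_N\|_{TV}\to0$. Since $-\lambda\le\lambda'\le\lambda$, we have $\lambda'=\phi\lambda$ with $\phi$ invariant and $|\phi|\le1$.

The first marginal of $\lambda$ is $\int m_w\,d\rho=\mu$. By (1), $\lambda_j(1\otimes H')\to\nu(H')$ for every bounded $H'$. Hence the second marginal is $\nu$. Moreover, approximating $H$ in $L^1(\nu)$ by continuous functions gives $\lambda_j'(F\otimes H)\to\lambda'(F\otimes H)$. The left side of (4) therefore equals $\langle H,\mathbb E_\lambda(\phi F\mid Y)\rangle$. The second factor lies in $V$ and has norm at most one. This proves (4).

*Step 3: genericity.* Given bounded $H$, choose $H_1\in V$ arbitrarily close to $\Pi H$. Applying (3) to $H_1$ and (4) to $H-H_1$ shows that $A_N(F\otimes H)$ converges a.e. By separability, $\sigma$-a.e. point is generic. By (1) and approximation, the limit is $m_{(w,y)}(F\otimes H)$ for every bounded $H$.

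*Step 4: splitting.* We have $\int m_{(w,y)}(1\otimes|H|)\,d\sigma=\|H\|_1$. So (4) extends to
$$\int|m_{(w,y)}(F\otimes H)|\,d\sigma\le\|\Pi H\|_2\qquad(H\in L^2(\nu)).$$
For fixed $H$, regard $F\mapsto m_{(w,y)}(F\otimes H)$ as a signed measure on $W$. By separability, for a.e. $(w,y)$ this measure is zero if $H\perp V$, and is given by the right side of (3) if $H$ has the form (2).

We may therefore evaluate it on the bounded function $R_w=F-\mathbb E_{m_w}(F\mid\Omega)$, chosen jointly measurably. If $(\rho,\mu)$ splits, then $m_{(w,w')}(R_w\otimes F')=0$ a.e. Thus
$$m_{(w,y)}(R_w\otimes H)=0\quad\text{a.e.}$$
for $H\in V+V^\perp$, and by continuity for all $H\in L^2(\nu)$. Taking $F,H$ in countable dense sets of continuous functions gives the splitting. ∎

The next lemma forces splitting by adjoining infinitely many samples to the base. The energy argument is familiar from proofs of de Finetti's theorem.

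Let $\rho$ be a measure over $P$ carried by generic points. Put $\mu=\bar\rho$ and $\tilde P=\mu^\infty$, and let $\tilde\Omega$ be the space of $\tilde P$. For any $\sigma$ over $P$, put $\tilde\sigma=\sigma\times_P\tilde P$, regarded as a measure over $\tilde P$.

**Lemma 3.** *Assume type I or II. If $\tilde\rho$ is carried by generic points, then $(\tilde\rho,\tilde\nu)$ splits over $\tilde P$ for every invariant $\nu$ over $P$.*

*Proof.* By Lemma 1(a), $\overline{\tilde\rho}=\tilde\mu$. We first show that $(\tilde\rho,\tilde\mu)$ splits. The measure
$$\tilde\rho\times_{\tilde P}\tilde\mu=\rho\times_P\mu\times_P\mu^\infty,$$
with coordinates $(w,w',\mathbf w)$, is a relabelled copy of $\tilde\rho$. So it is carried by generic points. For $F\in C(W)$, viewed as a function of the first coordinate, set
$$\mathcal E(w,\mathbf w)=\big\|\mathbb E_{m_{(w,\mathbf w)}}(F\mid\tilde\Omega)\big\|_{L^2(m_{(w,\mathbf w)})}^2.$$
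Conditioning on one more coordinate cannot decrease the norm, so $\mathcal E(w,(w',\mathbf w))\ge\mathcal E(w,\mathbf w)$. The two sides have the same distribution, so they agree a.e. Hence, under $m_{(w,w',\mathbf w)}$, the two conditional expectations of $F$ coincide. Letting $F$ run through a countable dense set shows that $(\tilde\rho,\tilde\mu)$ splits.

For type I, Lemma 2 finishes the proof.

For type II, replace each space $W$ by the $\mathbb Z$-space $(W\times\Sigma^{\mathbb Z},\hat T)$ and each measure $\sigma$ by $\sigma\otimes\mathbf p$. For generic $w,y$ we have
$$(m_w\otimes\mathbf p)\times_{m_\omega\otimes\mathbf p}(m_y\otimes\mathbf p)=(m_w\times_{m_\omega}m_y)\otimes\mathbf p.$$
So a pair of measures carried by generic points splits if and only if the replaced pair splits for Cesàro averages on $\mathbb Z$. Also $\overline{\tilde\rho\otimes\mathbf p}=\tilde\mu\otimes\mathbf p$. Apply Lemma 2 to $\mathbb Z$, over $\tilde P\otimes\mathbf p$. ∎

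**Proposition 4.** *Let $\rho$ be a measure over $P$ carried by generic points. If $\rho\times_P\bar\rho^{\,\infty}$ is $k$-good, then $\rho\times_P\nu$ is $k$-good for every invariant $\nu$ over $P$.*

*Proof.* We induct on $k$, for all bases $P$ simultaneously. Keep the notation above, so the hypothesis says that $\tilde\rho$ is $k$-good. Write $P^*=D\tilde P$ and $\sigma^*=D\tilde\sigma$.

Lemma 3 applies both to $\rho$ and to $\mu$, with the same $\tilde P$. By Lemma 1(b), for every invariant $\nu$ over $P$,
$$(\rho\times_P\nu)^*=\rho^*\times_{P^*}\nu^*,\qquad(\mu\times_P\nu)^*=\mu^*\times_{P^*}\nu^*. \tag{5}$$
The measures $P^*$ and $\nu^*$ are invariant. Since $\tilde\rho$ is $0$-good, Lemma 1(c) gives $\overline{\rho^*}=\mu^*$.

Put $\sigma=\rho\times_P\nu$. By Lemma 3, $\tilde\sigma$ is carried by generic points. By (5) and Lemma 1(a),
$$\overline{D\tilde\sigma}=\mu^*\times_{P^*}\nu^*=(\mu\times_P\nu)^*=D\,\overline{\tilde\sigma}.$$
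So $\tilde\sigma$ is $0$-good by Lemma 1(c), and hence so is its image $\sigma$. This settles $k=0$.

Let $k\ge1$. Iterating the second identity in (5) and comparing finite-dimensional marginals gives $(\mu^\infty)^*=(\mu^*)^\infty$, where the second power is taken over $P^*$. Consequently
$$\rho^*\times_{P^*}(\overline{\rho^*})^\infty=(\rho\times_P\mu^\infty)^*=D(\rho\times_P\mu^\infty\times_P\mu^\infty).$$
This is a relabelled copy of $D\tilde\rho$, so it is $(k-1)$-good. The induction hypothesis over $P^*$ shows that $D\tilde\sigma=\rho^*\times_{P^*}\nu^*$ is $(k-1)$-good. Therefore $\tilde\sigma$ and $\sigma$ are $k$-good. ∎

Taking $\Omega$ to be a point and $\rho=\delta_z$, and using Lemma 1(a), we obtain the following.

**Corollary 5.** *If $z$ is good and $\nu$ is an invariant measure on any space, then $(z,y)$ is good for $\nu$-a.e. $y$, and $\int m_{(z,y)}\,d\nu(y)=m_z\otimes\nu$.*

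## 3. Proof of Theorem A

For invariant $\mu$ and bounded $f$, put $\mu^{[0]}=\mu$, $f^{[0]}=f$, and
$$\mu^{[s+1]}=\int\delta_u\otimes m_u\,d\mu^{[s]}(u),\qquad f^{[s+1]}=f^{[s]}\otimes\overline{f^{[s]}}.$$
For $s\ge1$ define $\|f\|_{U^s(\mu)}^{2^s}=\int f^{[s]}\,d\mu^{[s]}\ge0$. For ergodic $\mathbb Z$-systems, $\|f\|_{U^{s+1}}=0$ means that $f$ is orthogonal to the Host–Kra factor $\mathcal Z_s$.

**Lemma 6.** *Let $z$ be good, $\nu$ invariant, $f,h$ bounded, and $s\ge1$. Suppose that $\|f\|_{U^{s+1}(m_z)}=0$, or that $\nu$ is ergodic and $\|h\|_{U^{s+1}(\nu)}=0$. Then $\|f\otimes h\|_{U^s(m_{(z,y)})}=0$ for $\nu$-a.e. $y$.*

*Proof.* Write $\operatorname{Lim}_g=\lim_N\int\cdot\,d\beta_N(g)$, and let $\mathcal C$ be complex conjugation. Repeated use of (1) gives, for any invariant $\mu$,
$$\|f\|_{U^s(\mu)}^{2^s}=\operatorname{Lim}_{g_s}\cdots\operatorname{Lim}_{g_1}c_f,\qquad c_f=\int\prod_{\epsilon\in\{0,1\}^s}\mathcal C^{|\epsilon|}f(g_s^{\epsilon_s}\cdots g_1^{\epsilon_1}x)\,d\mu(x).$$
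For product measures $c_{f\otimes h}=c_fc_h$. The Cauchy–Schwarz inequality gives
$$\|f\otimes h\|_{U^s(\mu\otimes\nu)}^2\le\|f\otimes\bar f\|_{U^s(\mu\otimes\mu)}\,\|h\otimes\bar h\|_{U^s(\nu\otimes\nu)}.$$
If $\mu$ is ergodic, then $\mu^{[1]}=\mu\otimes\mu$, so the first factor is $\|f\|_{U^{s+1}(\mu)}^2$. The same applies to $\nu$. Thus $\|f\otimes h\|_{U^s(m_z\otimes\nu)}=0$.

The operation $\mu\mapsto\mu^{[s]}$ is a composition of fixed Markov kernels, so it commutes with integration of measures. Corollary 5 now gives $\int\|f\otimes h\|_{U^s(m_{(z,y)})}^{2^s}\,d\nu(y)=0$. ∎

**Lemma 7.** *Let $z$ be good and let $u$ be any point of an $l$-step nilsystem. Then $(z,u)$ is good. If $\Phi$ is bounded and $\|\Phi\|_{U^{l+1}(m_z)}=0$, then $m_{(z,u)}(\Phi\otimes F)=0$ for every continuous $F$.*

*Proof.* We induct on $l$. The case $l=0$ holds because $\|\Phi\|_{U^1(m_z)}=|m_z(\Phi)|$.

Let $l\ge1$. Apply Corollary 5 with Haar measure on $L/\Gamma$ to choose $u'$ such that $(z,u')$ is good. For the second assertion, use Lemma 6 to arrange also that $\|\Phi\otimes F_1\|_{U^l(m_{(z,u')})}=0$ for all $F_1$ in a countable dense subset of $C(L/\Gamma)$.

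We recover $u$ from $u'$ and a point of lower step, using the group $L^\square$ of Green and Tao [GT]. The terms $L_j$ of the lower central series are closed, and $\Gamma\cap L_j$ is cocompact in $L_j$ (Mal'cev; see [HK, Chapter 10]). Put
$$L^\square=\{(v,v'):v^{-1}v'\in L_2\},\qquad\Gamma^\square=L^\square\cap\Gamma^2,\qquad\Delta=\{(t,t):t\in L_l\}.$$
An $l$-fold commutator in $L$ depends only on its arguments modulo $L_2$. Hence $L^\square/\Delta$ has step at most $l-1$, and $L^\square/\Delta\Gamma^\square$ is an $(l-1)$-step nilmanifold.

Write $u=a\Gamma$ and $u'=b\Gamma$. Let $G$ act on $L^\square/\Gamma^\square$ through $g\mapsto(a^{-1}\tau(g)a,\,b^{-1}\tau(g)b)$. Consider the equivariant maps $\pi_1,\pi_2,\pi_3$ sending $(v,v')\Gamma^\square$ to $av\Gamma$, $bv'\Gamma$ and $(v,v')\Delta\Gamma^\square$. They send the identity coset to $u$, $u'$ and a point $u''$.

The map $(\pi_2,\pi_3)$ is injective. Indeed, two points with the same image under $\pi_3$ differ by a central element $(t,t)\in\Delta$. Equality under $\pi_2$ then forces $t\in\Gamma$, so the points coincide. By compactness, $u$ is the image of $(u',u'')$ under a continuous equivariant map defined on a closed invariant set.

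By induction, $(z,u',u'')$ is good, so $(z,u)$ is good. Under the hypothesis on $\Phi$, induction also gives $m_{(z,u',u'')}(\Phi\otimes F_1\otimes F_2)=0$ for all continuous $F_2$. The Stone–Weierstrass theorem finishes the proof. ∎

*Proof of Theorem A.* By Varadarajan's theorem [V], we may assume that each $X_i$ is a compact metrizable $G$-space. Choose uniformly bounded continuous $f_{i,j}\to f_i$ in $L^1(\mu_i)$. Put $z_i=(x_0,\dots,x_i)$ and $\Phi_i=f_0\otimes\cdots\otimes f_i$. At stage $i$ impose these conditions on $x_i$:

1. $z_i$ is good and $m_{x_i}=\mu_i$.
2. $A_N|f_i-f_{i,j}|(x_i)\to\|f_i-f_{i,j}\|_1$ for every $j$.
3. If $i\ge1$, then for every $s\ge1$ the vanishing of $\|\Phi_{i-1}\|_{U^{s+1}(m_{z_{i-1}})}$ or of $\|f_i\|_{U^{s+1}(\mu_i)}$ implies $\|\Phi_i\|_{U^s(m_{z_i})}=0$.

The conditions are Borel in $z_i$ and do not involve later systems. By (1), Corollary 5 and Lemma 6, they hold for a.e. $x_i$ whenever they hold at the earlier stages.

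It suffices to treat $a(g)=F(\tau(g)u)$. By Lemma 7, $(z_k,u)$ is generic. Approximating each $f_i$ by $f_{i,j}$ and using conditions 1 and 2, we see that the averages converge to $m_{(z_k,u)}(\Phi_k\otimes F)$. Under either vanishing hypothesis, condition 3 gives $\|\Phi_k\|_{U^{l+1}(m_{z_k})}=0$. The limit is then zero by Lemma 7. ∎

## 4. Polynomial exponential sums along a typical orbit

The notation of Sections 4–6 is independent of the preceding sections. Fix integers $c,d\ge1$. Write $e(t)=e^{2\pi it}$, let $\mathbb E_J$ denote the average over a finite set $J$, and put
$$N_k=c2^k\ (k\ge0),\qquad\gamma(n)=(n,n^2,\dots,n^d),\qquad|\theta|=\sum_{j=1}^d|\sin\pi\theta_j|^{1/j}\ \ (\theta\in\mathbb T^d).$$
Distances on $\mathbb T^d$ refer to the metric $|\theta-\theta'|$, and the distance to the empty set is infinite. For $|n|\le N$,
$$|e(\theta\cdot\gamma(n))-e(\theta'\cdot\gamma(n))|\le2dN|\theta-\theta'|. \tag{6}$$

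A constant $A=A(d)\ge1$ will be fixed in Step 1 of Proposition 8, which does not involve $r$. Put $\varepsilon=1/(32A)$ and define $r\in(2,3)$ by $\frac12-\frac1r=\varepsilon$. Implicit constants depend only on $d$. For a sequence in a normed space, let
$$\|(u_k)\|_{V^r}=\sup_k\|u_k\|+\sup_{k_0<k_1<\cdots}\Big(\sum_i\|u_{k_{i+1}}-u_{k_i}\|^r\Big)^{1/r}.$$
Multiplication by a monotone $[0,1]$-valued sequence, or by the indicator of an interval, increases this norm by at most a bounded factor.

We use two standard results.

* **Weyl's inequality** ([GT, Proposition 4.3], after a shift and a change of basis). There is $C=C(d)$ with the following property. Let $I\ni0$ be an interval of $N$ integers, let $0<\delta<\frac12$, and suppose $|\mathbb E_{n\in I}e(\theta\cdot\gamma(n))|>\delta$. Then there is an integer $1\le q\le\delta^{-C}$ with $\|q\theta_j\|_{\mathbb R/\mathbb Z}\le\delta^{-C}N^{-j}$ for all $j$.
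* **Lépingle's inequality** [Le]. For $1<u<\infty$, every martingale satisfies $\big\|\,\|(Z_k)\|_{V^r}\big\|_{L^u}\lesssim_u\sup_k\|Z_k\|_{L^u}$.

**Definition.** Let $L\ge2$ be an integer and $K_s=(L2^s)^A$. A finite or infinite sequence $\psi_0,\psi_1,\dots$ of functions on $\mathbb T^d$ is *$L$-tame* if there are sets $\emptyset=\Lambda_0\subset\Lambda_1\subset\cdots\subset\mathbb T^d$, with $0\in\Lambda_1$ and $\#\Lambda_s\le K_s$, such that for all $s,k_0\ge0$ and all $\theta$,
$$N_{k_0}\operatorname{dist}(\theta,\Lambda_s)>K_s\quad\Longrightarrow\quad\|(\psi_k(\theta))_{k\ge k_0}\|_{V^r}\le L^22^{-s/2}. \tag{7}$$

A *grid interval* is a set $[iN_k,(i+1)N_k)\cap\mathbb Z$. Let $J_k(p)$ be the grid interval of length $N_k$ containing $p$.

**Proposition 8.** *Let $L$ be sufficiently large in terms of $d$, and let $|a_j|\le1$ for $0\le j<N_R$. For all but a proportion $O(1/L)$ of the integers $p\in[0,N_R)$, the sequence*
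$$\psi_k(\theta)=\mathbb E_{j\in J_k(p)}\,a_j\,e(\theta\cdot\gamma(j-p)),\qquad0\le k\le R,$$
*is $L$-tame.*

*Proof.* Polynomials $Q$ below are real and have degree at most $d$. Let $Q_p\in\mathbb T^d$ be the coefficient vector of $n\mapsto Q(p+n)-Q(p)$. Then
$$\psi_k(Q_p)=e(-Q(p))\,\mathbb E_{J_k(p)}\,a\,e(Q). \tag{8}$$

*Step 1: selecting frequencies.* Fix a level $s\ge1$, and put $\eta=2^{-s}$ and $M=L8^s$. Run through the grid intervals $J\subset[0,N_R)$ in order of decreasing length. For each $J$, select pairs $(J,Q)$ one at a time, for as long as this is possible under the following rules:

* $|\mathbb E_J\,a\,e(Q)|>\eta$;
* fewer than $M$ previously selected pairs $(J',Q')$ have $J'\supseteq J$;
* each of those pairs satisfies $|\mathbb E_J\,e(Q-Q')|\le1/M$.

Let $\ell=\sum|J|$, summed over the selected pairs. Let $F=\sum\zeta_{J,Q}1_Je(Q)$, where the unimodular constants satisfy $\zeta_{J,Q}\mathbb E_J\,a\,e(Q)>0$. Any earlier selected interval that meets $J$ contains $J$. The last two rules therefore give $\sum_j|F(j)|^2\le3\ell$. Hence
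$$\eta\ell\le\sum_ja_jF(j)\le(3\ell N_R)^{1/2},$$
so $\ell\le3\eta^{-2}N_R$.

Counting multiplicity, every $p$ lies in at most $M$ selected intervals. Discard the points that lie in exactly $M$. Their proportion is at most $3\eta/L$, which sums to at most $3/L$ over all levels.

Suppose that $p$ is retained and $|\psi_k(\theta)|>\eta$. Take $Q$ with $Q_p=\theta$. When selection on $J_k(p)$ ended, the pair $(J_k(p),Q)$ satisfied the first two rules, so it violated the third. Thus some selected $(J',Q')$ has $J'\supseteq J_k(p)$ and $|\mathbb E_{J_k(p)}e(Q-Q')|>1/M$. By Weyl's inequality there are $q\le M^C$ and $b\in\mathbb Z^d$ with
$$N_k|\theta-Q'_p-b/q|\lesssim M^C.$$

Put $\mathcal T_0=\emptyset$. Let $\mathcal T_s$ consist of all pairs $(J,\,Q+q^{-1}b\cdot\gamma)$, where $(J,Q)$ was selected at a level $t\le s$, $q\le(L8^t)^C$ and $b\in\{0,\dots,q-1\}^d$. For fixed $p$ and $q$, the vectors $(q^{-1}b\cdot\gamma)_p$ exhaust $(q^{-1}\mathbb Z/\mathbb Z)^d$. Define
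$$\mathcal P_s=\{(Q_p,\kappa):(J_\kappa(p),Q)\in\mathcal T_s\}.$$
All the bounds above are polynomial in $L2^s$. We can therefore fix $A=A(d)$ so that every $p$ lies in at most $K_s-1$ intervals of $\mathcal T_s$, counted with multiplicity, and so that every retained $p$ satisfies:

**(a)** If $|\psi_k(\theta)|>2^{-s}$, then some $(\xi,\kappa)\in\mathcal P_s$ has $k\le\kappa$ and $N_k|\theta-\xi|\le K_s-1$.

For $s=0$ this holds vacuously.

*Step 2: variation at selected frequencies.* Fix $(J,Q)\in\mathcal T_s$ with $|J|=N_\kappa$, and let $\eta=2^{-s}$. For $p$ uniform in $J$, the averages
$$Z_k=\mathbb E_{J_k(p)}\,a\,e(Q),\qquad k=\kappa,\kappa-1,\dots,0,$$
form a dyadic martingale. Suppose $|Z_\kappa|\le2\eta$. Stop at the first $k$, in this order, for which $|Z_k|>2\eta$ or $|Z_{k-1}-Z_k|>4\eta$. This is a stopping time, because the increments on the two halves of $J_k(p)$ are opposite.

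The stopped martingale is bounded by $6\eta$. It agrees with $Z$ on every interval $[k_1,\kappa]$ on which $|Z_k|\le2\eta$. By Lépingle's inequality with $u=2A+2$, its $V^r$ norm exceeds $L\eta^{1/2}$ with probability $O(\eta^{A+1}L^{-2A-2})$. Discard the corresponding $p\in J$.

Since $\sum_{\mathcal T_s}|J|\le K_sN_R$, this discards a proportion $O(\eta/L)$ at level $s$, and $O(1/L)$ in total. By (8), every remaining $p$ satisfies:

**(b)** If $(\xi,\kappa)\in\mathcal P_s$ and $|\psi_k(\xi)|\le2^{1-s}$ for $k_1\le k\le\kappa$, then $\|(\psi_k(\xi))_{k_1\le k\le\kappa}\|_{V^r}\le L2^{-s/2}$.

*Step 3: arbitrary frequencies.* Fix a remaining $p$ and any $\theta$. Let $\kappa_s$ be the largest $k\ge0$ for which some $(\xi,\kappa)\in\mathcal P_s$ has $k\le\kappa$ and $N_k|\theta-\xi|\le K_s$. Put $\kappa_s=-1$ if there is none. Then $-1=\kappa_0\le\kappa_1\le\cdots$. By (a), $|\psi_k(\theta)|\le2^{-s}$ for $k>\kappa_s$. In particular, $\psi_k(\theta)=0$ unless $k$ lies in one of the intervals $I_s=(\kappa_{s-1},\kappa_s]$. We claim that
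$$\|(\psi_k(\theta))_{k\in I_s}\|_{V^r}\lesssim L2^{-s/2}. \tag{9}$$

Assume $I_s\ne\emptyset$, and let $(\xi,\kappa)\in\mathcal P_s$ witness the definition of $\kappa_s$. Let $I_s'$ be the initial segment of $I_s$ on which $N_k|\theta-\xi|\le2^{-s}$. There are $O(\log K_s)$ other indices in $I_s$, and they contribute $O(2^{-s}\log K_s)=O(L2^{-s/2})$ to (9).

Suppose $I_s'\neq\emptyset$, and put $k_1=\kappa_{s-1}+1$. Then $|\psi_k(\xi)|\le2^{1-s}$ for all $k\ge k_1$. Otherwise (a) would give $(\xi',\kappa')\in\mathcal P_{s-1}$ with $k_1\le\kappa'$ and
$$N_{k_1}|\theta-\xi'|\le N_{k_1}|\theta-\xi|+N_{k_1}|\xi-\xi'|\le K_{s-1},$$
contradicting the definition of $\kappa_{s-1}$. So (b) applies. By (6), $\sum_{k\in I_s'}|\psi_k(\theta)-\psi_k(\xi)|\lesssim2^{-s}$. This proves (9).

For $s\ge1$, let $\Lambda_s$ consist of $0$ and the first coordinates of $\mathcal P_s$. If $N_{k_0}\operatorname{dist}(\theta,\Lambda_s)>K_s$, then $\kappa_s<k_0$. Summing (9) over the levels above $s$ bounds the norm in (7) by $O(L2^{-s/2})$. This is at most $L^22^{-s/2}$ for large $L$. ∎

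## 5. Tame multipliers converge almost everywhere

Let $(S^v)_{v\in\mathbb Z^d}$ be a measure-preserving action on $(Y,\nu)$, and let $h\in L^2(\nu)$. For a bounded function $\phi$ on $\mathbb T^d$, define $\phi(S)$ by the spectral theorem, so that $e(v\cdot\theta)$ corresponds to $h\mapsto h\circ S^v$. We repeatedly use
$$\Big\|\Big(\sum_k|\phi_k(S)h|^2\Big)^{1/2}\Big\|_2\le\sup_\theta\Big(\sum_k|\phi_k(\theta)|^2\Big)^{1/2}\|h\|_2. \tag{10}$$

We also use the Rademacher–Menshov inequality in the forms
$$\begin{aligned}
\big\|\max_{j\le J}|h_j|\big\|_2&\lesssim J^{2\varepsilon}\,\|(h_j)_{j\le J}\|_{V^r(L^2)},\\
\big\|\max_{j\le J}|\phi_j(S)h|\big\|_2&\lesssim J^{2\varepsilon}\sup_\theta\|(\phi_j(\theta))_{j\le J}\|_{V^r}\,\|h\|_2.
\end{aligned} \tag{11}$$
To obtain them, write $h_j-h_1$ as a sum of increments over dyadic intervals of distinct lengths. For each of the $O(\log 2J)$ lengths, bound the largest increment by the square function of all increments of that length, using (10) in the second case. Hölder's inequality passes from $\ell^2$ to $\ell^r$ at a cost $J^\varepsilon$.

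The next three lemmas adapt Bourgain's multi-frequency inequality [B] and its weighted versions [DLTT, NOT] to our metric. Put $B_k(\xi)=\{\theta:N_k|\theta-\xi|\le1\}$.

The function $\sin^2\pi\theta_j$ is conditionally negative definite, and so is its power with exponent $1/(2j)$. Hence, for $t>0$, $e^{-t|\theta|}$ is the Fourier transform of a symmetric probability measure $\pi_t$ on $\mathbb Z^d$.

**Lemma 9.** *For every $\xi$, we have $\big\|\,\|(1_{B_k(\xi)}(S)h)_k\|_{V^r}\big\|_2\lesssim\|h\|_2$.*

*Proof.* Passing to the action $(y,t)\mapsto(S^vy,t-\xi\cdot v)$ on $Y\times\mathbb T$ and the function $h(y)e(t)$, we may assume $\xi=0$.

We use Rota's dilation. Let $(y_n)$ be the stationary reversible Markov chain with transition operator $P=\sum_v\pi_{1/2}(v)S^v$. Then $P^nh(y_n)=\mathbb E(h(y_0)\mid y_n,y_{n+1},\dots)$ is a reversed martingale, and its conditional expectation given $y_0$ is $P^{2n}h(y_0)$. The inequalities of Lépingle and Jensen give the desired bound for $(P^{2N_k}h)_k$.

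The multiplier of $P^{2N_k}$ is $e^{-N_k|\theta|}$, and $\sum_k|e^{-N_k|\theta|}-1_{B_k(0)}(\theta)|^2\lesssim1$. Apply (10). ∎

Now let $\Lambda\subset\mathbb T^d$ be nonempty with $\#\Lambda\le K$, where $K\ge2$. Put $\delta(\theta)=\operatorname{dist}(\theta,\Lambda)$ and $U_k=\{\theta:N_k\delta(\theta)\le1\}$. For an interval $I$ of indices put $W_I=U_{\min I}\setminus\bigcap_{k\in I}U_k$. Disjoint intervals have disjoint sets $W_I$, and
$$1_{U_k}=1_{U_{\min I}}-1_{W_I}+1_{U_k}1_{W_I}\qquad(k\in I). \tag{12}$$

**Lemma 10.** *We have $\big\|\sup_k|1_{U_k}(S)h|\big\|_2\lesssim K^{6\varepsilon}\|h\|_2$.*

*Proof.* For each pair $\xi,\xi'\in\Lambda$, there are $O(\log K)$ indices $k$ with $\frac14\le N_k|\xi-\xi'|\le2K$. Make these indices singletons. This partitions the indices into $O(K^3)$ intervals. On each remaining interval, every pair satisfies either $N_k|\xi-\xi'|<\frac14$ throughout or $N_k|\xi-\xi'|>2K$ throughout.

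By (11), the first term in (12) contributes $O(K^{6\varepsilon}\|h\|_2)$. The functions $1_{W_I}(S)h$ are orthogonal, and they vanish for singletons. It therefore suffices to prove the lemma with $k$ restricted to one remaining interval $I$. Put $i=\min I$.

The first alternative above is an equivalence relation on $\Lambda$. Let $\Lambda'$ be a set of representatives. For $k\in I$, the balls $B_k(\xi)$ with $\xi\in\Lambda'$ are disjoint. Their union differs from $U_k$ only where $\frac34\le N_k\delta(\theta)\le1$, which happens for at most one $k$ for each $\theta$. By (10), it suffices to bound
$$\sup_{k\in I}\Big|\sum_{\xi\in\Lambda'}h_{k,\xi}\Big|,\qquad h_{k,\xi}=1_{B_k(\xi)}(S)h.$$

Compose this function with $S^v$, where $v$ is random with law $\pi_{N_i}$. This does not change its $L^2$ norm. Since $\mathbb E_v|e(v\cdot\theta)-e(v\cdot\xi)|^2\le2N_i|\theta-\xi|$, the spectral theorem gives
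$$\sum_{k\in I}\mathbb E_v\Big\|\sum_{\xi\in\Lambda'}\big(S^v-e(v\cdot\xi)\big)h_{k,\xi}\Big\|_2^2\le\sum_{k\ge i}\frac{2N_i}{N_k}\|h\|_2^2=4\|h\|_2^2.$$
We may thus replace $S^vh_{k,\xi}$ by $e(v\cdot\xi)h_{k,\xi}$.

Fix $y$. Let $w(y)$ be the $V^r$ norm of the $\ell^2(\Lambda')$-valued sequence $u_k=(h_{k,\xi}(y))_\xi$, $k\in I$. Minkowski's inequality and Lemma 9, applied to the orthogonal functions $h_{i,\xi}$, give $\|w\|_2\lesssim\|h\|_2$.

Greedily choose at most $1+K^{r/2}\lesssim K^2$ indices so that every $u_k$ is within $K^{-1/2}w(y)$ of a chosen vector. By Cauchy–Schwarz, replacing $u_k$ by that vector changes $\sum_\xi e(v\cdot\xi)u_{k,\xi}$ by at most $w(y)$.

The map $u\mapsto\sum_\xi e(v\cdot\xi)u_\xi$ has norm $O(1)$ from $\ell^2(\Lambda')$ to $L^2(\pi_{N_i})$, because the off-diagonal entries of its Gram matrix are at most $e^{-2K}$. Hence (11) gives
$$\Big(\mathbb E_v\sup_{k\in I}\Big|\sum_{\xi\in\Lambda'}e(v\cdot\xi)h_{k,\xi}(y)\Big|^2\Big)^{1/2}\lesssim K^{4\varepsilon}w(y).$$
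Square and integrate in $y$. ∎

**Lemma 11.** *Let $\alpha\ge1/K$. Suppose that $\phi_k$ is $O(N_k)$-Lipschitz, that $\phi_k(\theta)=0$ when $N_k\delta(\theta)>2K$, and that $\|(\phi_k(\theta))_k\|_{V^r}\le\alpha$ for every $\theta$. Then $\phi_k(S)h$ converges a.e., and*
$$\big\|\sup_k|\phi_k(S)h|\big\|_2\lesssim\alpha K^{8\varepsilon}\|h\|_2.$$

*Proof.* Let $\xi(\theta)$ be a Borel choice of a nearest point of $\Lambda$, and put $\tilde\phi_k(\theta)=\phi_k(\xi(\theta))1_{U_k}(\theta)$. The difference $|\phi_k-\tilde\phi_k|$ is always at most $2\alpha$. It is $O(N_k\delta)$ when $N_k\delta\le1/K$, and it vanishes when $N_k\delta>2K$. Thus
$$\sum_k|\phi_k-\tilde\phi_k|^2\lesssim\alpha^2\log K.$$
By (10), it suffices to prove both assertions for $\tilde\phi_k$.

Put $h_\xi=1_{\{\xi(\cdot)=\xi\}}(S)h$. Then
$$\tilde\phi_k(S)h=\sum_{\xi\in\Lambda}\phi_k(\xi)\,1_{B_k(\xi)}(S)h_\xi.$$
This converges a.e. by Lemma 9, since sequences of finite $r$-variation converge.

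For each $\xi$, the sequence $\phi_k(\xi)$ has at most $(2K)^r$ successive jumps larger than $\alpha/(2K)$. Taking a common refinement, we partition the indices into $O(K^4)$ intervals $I$ such that $|\phi_k(\xi)-\phi_i(\xi)|\le\alpha/K$ for all $\xi\in\Lambda$ and $k\in I$, where $i=\min I$. Put $h_I=(\tilde\phi_i1_{W_I})(S)h$. By (12), for $k\in I$,
$$\tilde\phi_k(S)h=\tilde\phi_i(S)h+\big(1_{U_k}(S)h_I-h_I\big)+\sum_{\xi\in\Lambda}\big(\phi_k(\xi)-\phi_i(\xi)\big)1_{B_k(\xi)}(S)h_\xi.$$

We bound the $L^2$ norm of the supremum over $I$ and $k\in I$ of each term. The first gives $O(\alpha K^{8\varepsilon}\|h\|_2)$ by (11). The second gives $O(\alpha K^{6\varepsilon}\|h\|_2)$ by Lemma 10, since $\sum_I\|h_I\|_2^2\le\alpha^2\|h\|_2^2$. The third gives $O(\alpha\|h\|_2)$ by Lemma 9. ∎

**Proposition 12.** *Suppose that $(\psi_k)_{k\ge0}$ is $L$-tame, $|\psi_k|\le1$, and $\psi_k$ is $2dN_k$-Lipschitz. Then $\psi_k(S)h$ converges a.e.*

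*Proof.* Let $\chi$ equal $1$ on $[0,1]$, equal $0$ on $[2,\infty]$, and be linear in between. Put
$$\chi_{s,k}(\theta)=\chi\big(N_k\operatorname{dist}(\theta,\Lambda_s)/K_s\big),\qquad\phi_k^s=\psi_k\,(\chi_{s,k}-\chi_{s-1,k}).$$
We have $\chi_{0,k}=0$, and $\chi_{s,k}\equiv1$ when $s$ is large in terms of $k$. So $\psi_k=\sum_{s\ge1}\phi_k^s$, with finitely many nonzero terms.

The value $\phi_k^s(\theta)$ vanishes unless $N_k\operatorname{dist}(\theta,\Lambda_{s-1})>K_{s-1}$, and the cutoffs are monotone in $k$. By (7), Lemma 11 applies to $(\phi_k^s)_k$ with $\Lambda=\Lambda_s$, $K=K_s$ and $\alpha$ a constant multiple of $L^22^{-s/2}$. Each sequence $\phi_k^s(S)h$ therefore converges a.e. Moreover,
$$\sum_s\big\|\sup_k|\phi_k^s(S)h|\big\|_2\lesssim\sum_sL^22^{-s/2}(L2^s)^{1/4}\|h\|_2<\infty.$$
Dominated convergence for the sum over $s$ finishes the proof. ∎

## 6. Proof of Theorem B

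Assume $|f|\le1$, and fix $c,d$. We use a random grid. Let $z_0$ be uniform in $\{0,\dots,c-1\}$, let $\epsilon_0,\epsilon_1,\dots$ be independent fair bits, and let $x\sim\mu$, all independent. Put $z_{k+1}=z_k+\epsilon_kN_k$ and
$$I_k=[-z_k,N_k-z_k)\cap\mathbb Z,\qquad\psi_k(\theta)=\mathbb E_{n\in I_k}f(T^nx)\,e(\theta\cdot\gamma(n)).$$

For each $R$, the integer $p=z_R$ is uniform in $[0,N_R)$ and independent of $x'=T^{-p}x$. Also $I_k+p=J_k(p)$ for $k\le R$. Applying Proposition 8 to $a_j=f(T^jx')$, we see that $(\psi_k)_{k\le R}$ is $L$-tame with probability $1-O(1/L)$.

These events decrease with $R$. On their intersection the infinite sequence is $L$-tame. Indeed, pass to a subsequence of $R$ along which each $\Lambda_s$, $s\ge1$, converges in the Hausdorff metric, and use the strict inequality in (7). The same compactness argument shows that tameness is closed under uniform limits, so the events are measurable. Letting $L\to\infty$, we conclude that almost surely $(\psi_k)_{k\ge0}$ is $L$-tame for some $L$.

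Let $X'$ be the set of $x$ with the following two properties:

1. For all $c,d$ and a.e. $z=(z_k)$, the sequence $(\psi_k)$ is $L$-tame for some $L$.
2. The averages $\frac1N\sum_{n\le N}f(T^nx)e(Q(n))$ converge for every real polynomial $Q$.

The first holds a.e. by Fubini's theorem. The second is Lesigne's polynomial Wiener–Wintner theorem; it also follows from Theorem A with $k=0$, since $e(Q(n))$ is a nilsequence. Thus $\mu(X')=1$.

Fix $x\in X'$ and the remaining data of the theorem. Absorb the constant terms of the polynomials into $h$. Then $S_1^{P_1(n)}\cdots S_m^{P_m(n)}=S^{\gamma(n)}$ for some $d$ and some $\mathbb Z^d$-action $S$. The maximal function of the unweighted polynomial averages is bounded on $L^q$ for $q>1$ [B, MT]. Since $|f|\le1$, it suffices to treat $|h|\le1$. Put
$$b_n(y)=f(T^nx)\,h(S^{\gamma(n)}y),\qquad n\in\mathbb Z.$$
By property 2 and the spectral theorem, $\frac1N\sum_{n=1}^Nb_n$ converges in $L^2(\nu)$ to some $h^*$.

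Fix $c$. By property 1, (6), Proposition 12 and Fubini's theorem, for a.e. $y$ the averages
$$\mathbb E_{n\in I_k}b_n(y)=\psi_k(S)h(y)$$
converge for a.e. $z$. Changing $z_0$ or finitely many bits shifts $I_k$ by a bounded amount and does not change the limit. By Kolmogorov's zero–one law, the limit is a.s. a constant $\ell_c(y)$.

For any $0<\delta<1$, the event $z_k\le\delta N_k$ has probability at least $\delta$. On this event, the averages of $b_n(y)$ over $I_k$ and over $[1,N_k]$ differ by at most $2\delta+2/N_k$. Convergence in probability with respect to $z$ therefore gives
$$\limsup_k\Big|\frac1{N_k}\sum_{n=1}^{N_k}b_n(y)-\ell_c(y)\Big|\le2\delta.$$
So the averages converge a.e. along $N=c2^k$, and the limit must be $h^*$. This holds for all $c$ outside a single null set.

Finally, for any integer $C\ge1$, every large $N$ is within a factor $1+1/C$ of some $c2^k$ with $C\le c<2C$. Since $|b_n|\le1$, the full sequence of averages converges a.e. to $h^*$. ∎
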